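\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Mat}{\mathrm{M}_n}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\pot}[1]{[\![#1]\!]}
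\newcommand{\rpot}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[Irreducibility of deformation rings]{Irreducibility of potentially crystalline deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the non-zero potentially crystalline deformation rings of a tame mod $p$ Galois representation are domains when the Hodge--Tate weights are regular and small compared to the gaps of the tame inertial type. For $\GL_n$ over unramified fields, this confirms a conjecture of Le--Le Hung--Levin--Morra, who obtained the result under an inexplicit genericity condition. Our bound is linear and sharp. It also applies to ramified fields, to split reductive groups and to types with repeated characters, so it covers crystalline deformation rings in the range $eh<p-1$.
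\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Local deformation rings with conditions from $p$-adic Hodge theory have been central to modularity lifting since the work of Wiles and Taylor--Wiles \cite{Wil95,TW95}, where they are formally smooth. Kisin \cite{Kis09} discovered that one can give up smoothness if one controls the irreducible components, because the support of a patched module is a union of those. He constructed the rings for all weights and types in \cite{Kis08}. Their components are hard to determine, and the main progress in arbitrary dimension has come from the local models of Le--Le Hung--Levin--Morra \cite{LLHLM23}. Let us fix the objects under study.

\begin{definition}\label{defn_rings}
Let $K/\Q_p$ be a finite extension with ramification index $e$, residue degree $f$, absolute Galois group $\Gamma_K$ and inertia group $I_K$. Let $O$ be the ring of integers in a large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. Let $G\subset \GL_n$ be a closed split connected reductive $O$-subgroup with Lie algebra $\fg$ and $d$ positive roots.

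A Hodge type $\lambda$ is a family of conjugacy classes $\lambda_\kappa$ of cocharacters of $G$, indexed by the embeddings $\kappa\colon K\to\bar\Q_p$. It is \emph{regular} if each $\lambda_\kappa$ is, and has \emph{width at most $h$} if the weights of all the $\lambda_\kappa$ on $O^n$ lie in one interval $[a,a+h]$ with $a\in\Z$. Given $\rhobar\colon\Gamma_K\to G(\F)$ and a tame inertial type $\tau\colon I_K\to G(O)$, we write $R_{\rhobar}^{\lambda,\tau}$ for the reduced $O$-flat quotient of the framed deformation ring that parametrizes potentially crystalline $G$-valued lifts of type $(\lambda,\tau)$. The cyclotomic character has weight $-1$.
\end{definition}

For unramified $K$ and trivial $\tau$, these rings are understood in and near the Fontaine--Laffaille range, see \cite{CHT08,BL20,Bar20}. Now let $K$ be unramified, $G=\GL_n$, $\lambda$ regular and $\rhobar$ tame. The main local theorem of \cite{LLHLM23} says that $R_{\rhobar}^{\lambda,\tau}$ is a domain or zero, provided that a certain polynomial does not vanish modulo $p$ at the parameters of $\tau$. It underlies the results of that paper on the Breuil--M\'ezard and Serre weight conjectures, and Lee \cite{Lee23} proved the analogue for $\GSp_4$. The polynomial is not explicit. It comes from Elkik's approximation theorem and from spreading out a statement in equal characteristic, where loop rotation contracts a chart of the local model to a point.

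In \cite[\S1.3]{LLHLM23} it is conjectured that a combinatorial genericity condition is enough, with a bound that may depend on the singularities of the local models. The evidence given there consists of the minimal regular weight for $n\le 3$ and of some special loci. Over ramified fields, there are computations for particular shapes \cite{LLHLM22}, as well as degenerations and resolutions of the crystalline spaces \cite{Bar21,Bar23,BLHL26}, but we know of no comparable irreducibility theorem in arbitrary dimension.

Our approach does not identify the deformation ring with a local model. It uses only the following well-known consequence of the structure of the generic fiber.

\begin{lemma}\label{lem_connected}
If $\Spec R_{\rhobar}^{\lambda,\tau}[1/p]$ is non-empty and connected, then $R_{\rhobar}^{\lambda,\tau}$ is a domain.
\end{lemma}

\begin{proof}
The ring $R_{\rhobar}^{\lambda,\tau}[1/p]$ is regular, by \cite[Theorem 3.3.8]{Kis08} for $\GL_n$ and by \cite{Bal12} in general, see also \cite[\S3]{BG19}. Being connected, it is a domain, and it contains $R_{\rhobar}^{\lambda,\tau}$ by flatness.
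\end{proof}

We measure the genericity of $\tau$ by one rational number. For $N$ prime to $p$, let $\omega_N\colon I_K\to\bar\Q_p^\times$ be a fundamental character of order $N$, given by the action of $I_K$ on an $N$-th root of a uniformizer. For suitable $N$, the eigencharacters of $\tau$ on $\bar\Q_p^n$ are $\omega_N^{c_1},\dots,\omega_N^{c_n}$, and we set
\begin{equation}
\gap(\tau)=(p-1)\min\Big\{x>0 \;\Big|\; x\in \frac{p^r(c_i-c_{i'})}{N}+\Z\text{ for some }r\ge0,\ i,\ i'\Big\}.
\end{equation}
This is independent of the choices. We allow $i=i'$, so $\gap(\tau)\le p-1$, with equality for trivial $\tau$. Repeated eigencharacters do not make the gap small.

\begin{theorem}\label{thm_main}
Let $\lambda$ be regular of width at most $h\ge1$, and let $\tau$ be a tame inertial type with $\gap(\tau)>eh$. Then $R_{\rhobar}^{\lambda,\tau}$ is a domain or zero for every tamely ramified $\rhobar\colon\Gamma_K\to G(\F)$.
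\end{theorem}

The first case of the next corollary is the conjecture of \cite{LLHLM23}, in a stronger form where the bound does not depend on any singularities.

\begin{corollary}\label{cor_main}
Let $\lambda$ be regular, $\rhobar$ tame and $h\geq 1$. Then $R_{\rhobar}^{\lambda,\tau}$ is a domain or zero in each of the following cases:
\begin{enumerate}
\item $K$ is unramified, $G=\GL_n$ with $n\geq 2$, we have $\langle\lambda_\kappa,\alpha\rangle\le h$ for all $\kappa$ and all roots $\alpha$, and $\tau$ is $(h+1)$-generic in the sense of \cite{LLHLM23};
\item $K$ and $G$ are arbitrary, $\tau$ is trivial, $\lambda$ has width at most $h$, and $eh<p-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The second case is immediate. In the first, a twist by a crystalline character puts all weights in $[0,h]$. If $\tau$ is $m$-generic, then its lowest alcove presentation writes each $p^r(c_i-c_{i'})/N$ with $i\neq i'$, modulo $\Z$, as $x=\sum_{t\ge1}b_tp^{-t}$ for integers $b_t$ with $m<|b_t|<p-m$. Therefore
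\[
\frac{m}{p-1}=\frac{m+1}{p}-\frac{p-m-1}{p(p-1)}\le |x|\le 1-\frac{m}{p-1},
\]
and $\gap(\tau)\ge m$.
\end{proof}

\begin{remark}\label{rem_sharp}
The inequality in Theorem \ref{thm_main} must be strict. Let $G=\GL_2$, and take any $K$ and $h$ with $2eh\le p-1$ or $eh=p-1$. Let $\tilde\omega$ be the Teichm\"uller lift of the mod $p$ cyclotomic character and put $\xi=(\tilde\omega\chi_{\mathrm{cyc}}^{-1})^h$. Choose unramified characters $\alpha_1,\alpha_2$ whose reductions are distinct on $\Gamma_{K(\mu_p)}$. Then $\alpha_1\xi\oplus\alpha_2$ and $\alpha_1\oplus\alpha_2\xi$ lift the same unramified $\rhobar$. Both have weights $\{0,h\}$ and type $\tau=1\oplus\tilde\omega^h$, and $\gap(\tau)=eh$.

The trace of the linearized crystalline Frobenius over $K(\mu_p)$ is an element of $R_{\rhobar}^{\lambda,\tau}[1/p]$ by \cite[Theorem 2.5.5]{Kis08}. Its values are integral, so it lies in the normalization of $R_{\rhobar}^{\lambda,\tau}$ by \cite[Proposition 7.3.6]{dJ95}. Its values at our two lifts reduce to distinct elements of $\F$, given by $\alpha_2$ and $\alpha_1$ respectively. So the normalization is not local, and $R_{\rhobar}^{\lambda,\tau}$ is not a domain.
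\end{remark}

We now describe the proof. Up to some auxiliary parameters, the generic fiber is a tube inside an open polydisc, whose coordinates $x_k$ are the coefficients of the Frobenius on a Breuil--Kisin module. Here $x_k$ has weight $k>0$ for the rotation of the variable $u$. The use of this contraction in equal characteristic is due to \cite{LLHLM23}, and it was carried over to general groups and parahoric levels in \cite[\S2]{GL24}. In mixed characteristic, rotation moves the roots of the Eisenstein polynomial, so it does not act on the tube. We use it to compare different radii.

Let $\pi_L$ be a root of the Eisenstein polynomial. Substituting $su$ for $u$ and reducing to characteristic $p$, we see one and the same cone for all $s$ with $|\pi_L|<|s|<1$. For $s=\pi_L$ the roots separate, and we see part of a product of flag varieties. This makes the affinoid $|x_k|\le|\pi_L|^k$ irreducible. When $\lambda$ is regular, the dimension of the cone is at most that of the tube. A homogeneous system of parameters of the cone must then vanish somewhere on every component of the tube, and homogeneity forces each of these zeros into the affinoid. Thus the tube is connected.

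Section \ref{sec_geometry} treats the two reductions. Sections \ref{sec_BK} and \ref{sec_monodromy} give a normal form for Breuil--Kisin modules and an approximation to the monodromy condition. They follow the pattern of \cite{LLHLM18,LLHLM23}, with estimates that hold in the whole range $\gap(\tau)>eh$. Regularity is used only in the dimension count, and we leave open whether Theorem \ref{thm_main} holds without it.

\section{Geometry in equal characteristic}\label{sec_geometry}

In this section, we study the equations that will appear as reductions of the deformation ring. Fix integers $a$ and $e,h,N\ge1$ with $h<p$ and $p\nmid N$, and put
\begin{equation}\label{eq_constants}
b=a+h,\qquad \ell=eN,\qquad H=h\ell.
\end{equation}
We assume that $\Sigma=\mu_N(O)$ has order $N$. Given a homomorphism $\theta\colon\Sigma\to\GL_n(O)$, an integer $k$ is an \emph{exponent} of $\theta$ if $\zeta\mapsto\zeta^k$ is a quotient of two eigencharacters of $\theta$. A matrix $\xi$ of Laurent series is \emph{$\theta$-invariant} if $\xi(\zeta u)=\theta(\zeta)^{-1}\xi(u)\theta(\zeta)$ for all $\zeta\in\Sigma$. In this case, $u^k$ occurs in $\xi$ only if $k$ is an exponent of $\theta$.

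Fix $\theta\colon\Sigma\to G(O)$ and a cocharacter $\nu$ of $G$ that commutes with $\theta$ and has weights in $[a\ell,b\ell]$. Set $\psi(\zeta)=\theta(\zeta)\zeta^\nu$. A prime on a matrix denotes its derivative in $u$.

\begin{definition}\label{defn_Y}
Let $B_0$ be an $O$-algebra and let $P\in B_0[u^N]$ be monic of degree $\ell$ in $u$. For a $B_0$-algebra $B$, let $Y_P(B)$ be the set of $X\in G(B[u,P^{-1}])$ such that:
\begin{enumerate}
\item[(a)] $P^{-a}X$ and $P^bX^{-1}$ are polynomial;
\item[(b)] $Xu^{-\nu}\in 1+u^{-1}\Mat(B\pot{u^{-1}})$;
\item[(c)] $X(\zeta u)=\theta(\zeta)^{-1}X(u)\psi(\zeta)$ for all $\zeta\in\Sigma$;
\item[(d)] $PX'X^{-1}$ is polynomial.
\end{enumerate}
We write $Y_0$ for $Y_P$ when $B_0=\F$ and $P=u^\ell$.
\end{definition}

If (a) and (b) hold, then
\begin{equation}\label{eq_coordinates}
u^{a\ell}P^{-a}Xu^{-\nu}=1+\sum_{k=1}^Hx_ku^{-k},\qquad x_k\in\Mat(B).
\end{equation}
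We call the entries of $x_k$ the \emph{coordinates of weight $k$} of $X$. Conversely, any choice of the $x_k$ defines an element $X\in\GL_n(B\rpot{u^{-1}})$ satisfying (b), and the other conditions ask for the vanishing of coefficients of certain series in $u^{-1}$. So $Y_P$ is a closed subscheme of affine space. The substitution $X(u)\mapsto X(su)s^{-\nu}$ preserves $Y_0$ and multiplies $x_k$ by $s^{-k}$. Hence $Y_0$ is a cone with vertex $u^\nu$.

We use the affine Grassmannian $\Gr=G\pot{u}\backslash G\rpot{u}$. Over an algebraically closed field, every point lies in the right $G\pot{u}$-orbit $\Gr_\mu$ of some $u^\mu$, and we call the conjugacy class of $\mu$ its \emph{type}. Loop rotation contracts $\Gr_\mu$ onto the flag variety $u^\mu G$. The next two propositions extend computations in \cite{LLHLM23} for Iwahori level and in \cite{Bar21,Bar23} for hyperspecial level.

\begin{proposition}\label{prop_cone}
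Assume that no exponent $k$ of $\psi$ with $0<k<H$ is divisible by $p$. Then
\[
\dim Y_0\le ed+\tfrac12(\dim\fg^\psi-\dim\fg^\theta).
\]
\end{proposition}

\begin{proof}
We work over $\bar\F$. Conditions (a) and (d) define a closed subscheme $Z\subset\Gr$ that meets finitely many orbits $\Gr_\mu$. Let $\Sigma$ act on $\Gr$ by $X\mapsto X(\zeta u)\psi(\zeta)^{-1}$. The map $Y_0\to Z$ is injective on points by (b), and its image is fixed by $\Sigma$ by (c). It is therefore enough to bound the tangent space $T$ of $Z\cap\Gr_\mu^\Sigma$ at a point $X$ coming from $Y_0$.

Put $\Lambda=\fg\pot{u}$ and $\Lambda_X=X^{-1}\Lambda X$, and consider
\[
Q_1=\Lambda/(\Lambda\cap\Lambda_X),\qquad Q_2=u\Lambda/(u\Lambda\cap u^{1-\ell}\Lambda_X).
\]
The group $\Sigma$ acts on them by $\xi\mapsto\Ad(\psi(\zeta))\xi(\zeta u)$. If $\xi=X^{-1}\eta X$ with $\eta\in\Lambda$, then $X\xi'X^{-1}=\eta'+[\eta,X'X^{-1}]$ lies in $u^{-\ell}\Lambda$. So $\xi\mapsto u\xi'$ induces an equivariant map $Q_1\to Q_2$. The tangent vectors to $\Gr_\mu$ at $X$ are the $X(1+\epsilon\xi)$ with $\xi\in Q_1$, and such a vector satisfies (d) exactly when $X\xi'X^{-1}\in u^{-\ell}\Lambda$. Hence $T$ lies in the kernel of $Q_1^\Sigma\to Q_2^\Sigma$. By (a), we have $u^H\Lambda\subset\Lambda_X$, so $Q_2^\Sigma$ is spanned by $\psi$-invariant monomials of degrees $0<k<H$. These degrees are prime to $p$, so the map is onto and
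\[
\dim T\le\dim Q_1^\Sigma-\dim Q_2^\Sigma.
\]
Condition (c) also shows that $\Ad(X)$ identifies $(\Lambda_X/u\Lambda_X)^\Sigma$ with $\fg^\theta$.

The spaces $Q_1$, $Q_2$ and $\Lambda_X/u\Lambda_X$ are fibers of $\Sigma$-equivariant vector bundles on $\Gr_\mu$. The dimensions of their invariants are thus locally constant on $\Gr_\mu^\Sigma$. As loop rotation commutes with $\Sigma$, we may compute them at a point of $u^\mu G$ fixed by $\psi(\Sigma)$. Its stabilizer in $G$ is a parabolic subgroup, which has a maximal torus containing the cyclic group $\psi(\Sigma)$. So we may suppose that $X=u^\mu$ for a cocharacter $\mu$ of this torus.

For a root $\alpha$, write the $\alpha$-part of $\Lambda_X$ as $u^{m_\alpha}\fg_\alpha\pot{u}$, and let $c_\alpha\in\Z/N$ be the class of those $k$ for which $u^k\fg_\alpha$ is invariant. Then $m_{-\alpha}=-m_\alpha$ and $c_{-\alpha}=-c_\alpha$. Only roots with $m_\alpha>0$ contribute to $Q_1$ and $Q_2$, in degrees $0\le k<m_\alpha$ and $0<k\le m_\alpha-\ell$ respectively. The interval $(m_\alpha-\ell,m_\alpha]$ contains $e$ integers of class $c_\alpha$. So $\alpha$ contributes at most $e+\iota_\alpha$ to $\dim Q_1^\Sigma-\dim Q_2^\Sigma$, where
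\[
\iota_\alpha=\mathbf 1_{c_\alpha\equiv0}-\mathbf 1_{c_\alpha\equiv m_\alpha}.
\]
We have $\iota_{-\alpha}=\iota_\alpha$, and $\iota_\alpha=0$ if $m_\alpha=0$. The sum of the $\iota_\alpha$ over all roots equals $\dim(\Lambda/u\Lambda)^\Sigma-\dim(\Lambda_X/u\Lambda_X)^\Sigma=\dim\fg^\psi-\dim\fg^\theta$. As there are at most $d$ roots with $m_\alpha>0$, the bound follows.
\end{proof}

\begin{proposition}\label{prop_flags}
Let $P\in\F[u^N]$ have $\ell$ distinct roots in $\F^\times$, and let $z_1,\dots,z_e$ represent their $\Sigma$-orbits. The locus in $Y_P$ where $X$ has prescribed types at $z_1,\dots,z_e$ is open and closed, and it admits a monomorphism to a product of $e$ flag varieties of $G$.
\end{proposition}

\begin{proof}
Put $t=u-z_i$. In the affine Grassmannian with parameter $t$, let $Z_i$ be the closed subscheme where $t^{-a}X$, $t^bX^{-1}$ and $tX'X^{-1}$ have no pole. For a $B$-point of $Z_i$, the lattice spanned by the rows of $X$ lies between $t^bB\pot{t}^n$ and $t^aB\pot{t}^n$, and it is stable under $t\,d/dt$. On the quotient of these two modules, this operator is diagonal with eigenvalues $a,\dots,b-1$, which are distinct modulo $p$. So the lattice is graded. Since the affine Grassmannian of $G$ is a subfunctor of that of $\GL_n$, the scheme $Z_i$ is pointwise fixed by loop rotation.

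It follows that the reduced subscheme of $Z_i$ is a finite disjoint union of flag varieties $t^\mu G$. The tangent space of $Z_i$ at $t^\mu$ lies in the degree zero part of $\fg\rpot{t}/\Ad(t^{-\mu})\fg\pot{t}$, which is the tangent space of $t^\mu G$. Hence $Z_i$ is reduced.

It remains to see that $Y_P\to\prod_iZ_i$ is a monomorphism. If $X_1$ and $X_2$ have the same image, then $X_1X_2^{-1}$ has no pole at the $z_i$. By (c) it has no pole at any root of $P$, so it is polynomial. By (b) it equals $1$.
\end{proof}

To apply this, we need to know that types are preserved under reduction.

\begin{lemma}\label{lem_type}
Let $O'$ be the ring of integers in a finite extension of $O[1/p]$. Let $X\in G(O'\rpot{t})$ and $\Omega\in\varpi\Mat(O'\pot{t})$. If $t^{-a}X$, $t^bX^{-1}$ and $t(X'X^{-1}-X\Omega X^{-1})$ have no pole, then $X$ has the same type at the two points of $\Spec O'$.
\end{lemma}

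\begin{proof}
At either geometric point, write $X=k_1t^\mu k_2$ with $k_1,k_2\in G\pot{t}$. Then
\[
X'X^{-1}-X\Omega X^{-1}=k_1'k_1^{-1}+\Ad(k_1)\big(\mu/t+\Ad(t^\mu)(k_2'k_2^{-1}-k_2\Omega k_2^{-1})\big).
\]
So the residue is conjugate to the sum of $\mu$ and a strictly block triangular matrix, and its eigenvalues are the weights of $\mu$. These lie in $[a,b]$, which injects into $\F_p$. Thus the generic type $\mu$ and the special type $\bar\mu$ have the same weights on $O^n$, with multiplicities. The sum of the squares of the weights is a positive definite form on cocharacters, invariant under the Weyl group. By the closure relations in $\Gr$, the cocharacter $\bar\mu$ lies in the convex hull of the Weyl orbit of $\mu$. As it has the same length as $\mu$, it belongs to that orbit.
\end{proof}

\section{Breuil--Kisin modules}\label{sec_BK}

From now on, we assume the hypotheses of Theorem \ref{thm_main} and that $R=R_{\rhobar}^{\lambda,\tau}$ is non-zero. In particular $eh<p-1$, so $h<p$ and $p\nmid e$. We are free to enlarge $O$. By a \emph{point} of an $O$-algebra we mean a homomorphism to the ring of integers $O'$ in a finite extension of $O[1/p]$. An element of $R$, or of a power series ring over $R$, that vanishes at all points is zero.

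Choose $N$ prime to $p$ and divisible by $p-1$, an $N$-th root $\pi_L$ of a uniformizer $\pi$ of $K$, and a finite unramified extension $L/K(\pi_L)$. We do this so that $L/K$ is Galois, $\mu_p\subset L$, and both $\rhobar|_{\Gamma_L}$ and $\tau|_{I_L}$ are trivial. We assume that $O[1/p]$ contains the images of all embeddings of $L$, and use one of them to view $\pi_L$ in $O$. We keep the notation \eqref{eq_constants} and define the integer $\delta=N\gap(\tau)/(p-1)$. Our hypothesis reads
\begin{equation}\label{eq_hyp}
(p-1)\delta>H.
\end{equation}

Compatible $p$-power roots of $\pi_L$, and their $N$-th powers, generate extensions $L_\infty/L$ and $K_\infty/K$ with $\Gal(L_\infty/K_\infty)=\Gal(L/K)$. Let $\fS=W(k_L)\pot{u}$, embedded in $A_{\mathrm{inf}}$ by $u=[\pi_L^\flat]$. The Eisenstein polynomial $E$ of $\pi_L$ lies in $W(k_K)[u^N]$ and has degree $\ell$. By Fontaine's theory, representations $\rho$ of $\Gamma_{K_\infty}$ are equivalent to \'etale $\varphi$-modules $M(\rho)$ over the $p$-adic completion of $\fS[1/u]$ with a semilinear action of $\Gal(L/K)$.

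The action of inertia is a $\Z/N$-grading for which $u$ has degree $1$ and $\varphi$ multiplies degrees by $p$. This grading descends along the unramified extension $L/K(\pi_L)$. So, if $\rho$ has coefficients in a complete local $O$-algebra $B$, then $M(\rho)$ amounts to free modules $M_j$ over the completion of $B\rpot{u}$, indexed by the embeddings $j\in\Z/f$ of $W(k_K)$ in $O$. They carry $B$-linear actions of $\Sigma$ over $u\mapsto\zeta u$, and $B$-linear maps $\varphi\colon M_{j-1}\to M_j$ over $u\mapsto u^p$, with $\zeta\circ\varphi=\varphi\circ\zeta^p$. One recovers $M(\rho)$ as a sum of copies of the $M_j$, one for each embedding of $W(k_L)$. We write $E_j\in O[u^N]$ for the image of $E$ under $j$.

The quotient $\GL_n/G$ is affine, see \cite[\S9]{Alp14}. So we may choose a finite free representation $W$ of $\GL_n$ and a vector $\bw\in W$ whose orbit map is a closed immersion $\GL_n/G\to W$. If $\rho$ is $G$-valued, then $\bw$ gives $\Sigma$-invariant vectors $\bw_j$ in the associated modules $W(M_j)$, with $\varphi(\bw_{j-1})=\bw_j$. The coordinates of $\bw_j$ in any basis of $M_j$ form a section of $\GL_n/G$. We speak of a \emph{$G$-basis} if this section is $\bw$.

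At a point of $R$, the restriction of $\rho$ to $\Gamma_L$ is crystalline. By \cite{Kis06} and \cite[Theorem 1.2.1]{Kis10}, there is a unique finite free $\fS$-lattice $\fM\subset M(\rho)$ of finite $E$-height, and its formation is a tensor functor. It corresponds to $\Sigma$-stable free $O'\pot{u}$-lattices $\fM_j\subset M_j$. We use the following properties.
\begin{enumerate}
\item[(K1)] We have $E_j^b\fM_j\subset\varphi^*\fM_{j-1}\subset E_j^a\fM_j$ and, by functoriality, $\bw_j\in W(\fM_j)$.
\item[(K2)] By the comparison with $D_{\mathrm{cris}}$, the eigencharacters of $\Sigma$ on $\fM_j/u\fM_j$ are those of $\tau$, read through a fundamental character. So they are independent of the point, and every non-zero exponent has absolute value at least $\delta$. By the comparison with $D_{\mathrm{dR}}$, the type at a given root of $E_j$ of the matrix of $\varphi$ in $G$-bases is one of the $\lambda_\kappa$, again independent of the point.
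\item[(K3)] Let $A_j$ be the matrix of $\varphi\colon M_{j-1}\to M_j$ in bases of the $\fM_j$. Let $\cN_j\in u\Mat(O'[1/p]\pot{u})$ be the unique solution of
\begin{equation}\label{eq_connection}
\cN_j=-uA_j'A_j^{-1}+pA_j\varphi(\cN_{j-1})A_j^{-1}.
\end{equation}
Then $E_j\cN_j$ converges on the disc $|u|\le|\pi_L|$. Indeed, $\cN_j\,du/u$ is the matrix of the connection of \cite[\S1.2]{Kis06}, whose only poles are simple ones at the zeros of the $\varphi^i(E)$.
\item[(K4)] For any stable $\Z_p$-lattice in a crystalline representation of $\Gamma_L$, with Breuil--Kisin module $\fM$, and any $\sigma\in\Gamma_L$, we have $(\sigma-1)\fM\subset J\otimes_\fS\fM$. Here $J\subset A_{\mathrm{inf}}$ is generated by $u\varphi^{-1}([\varepsilon]-1)$, with $\varepsilon$ a generator of $\Z_p(1)$. This is due to Gee--Liu--Savitt \cite{GLS14}. The stated form is in \cite[\S2.1]{Bar20} for non-negative weights, and extends by twisting.
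\end{enumerate}

For an Artinian $R$-algebra $B$, call a family of $\Sigma$-stable projective $B\pot{u}$-lattices in the $M_j$ \emph{admissible} if it satisfies the inclusions in (K1) and has the eigencharacters in (K2). The next lemma is a form of the usual argument for the triviality of Kisin varieties, compare \cite[\S3]{LLHLM18}.

\begin{lemma}\label{lem_order}
Let $B$ be a finite local $\F$-algebra over $R$, and let $\fM,\mathfrak N$ be admissible. Let $\Xi_j\subset\End(M_j)$ be finite sets, containing some non-zero element, such that $\varphi$ transports $\Xi_{j-1}$ onto $\Xi_j$. Let $k$ be the largest integer with $\Xi_j\fM_j\subset u^k\mathfrak N_j$ for all $j$. Then $|k|<\delta$. If the elements of all $\Xi_j$ commute with $\Sigma$, then $k=0$. In particular, $\fM=\mathfrak N$.
\end{lemma}

\begin{proof}
In bases of the lattices, corresponding elements satisfy $\xi_j=\tilde A_j\varphi(\xi_{j-1})A_j^{-1}$, where $A_j$ and $\tilde A_j$ are the two Frobenius matrices. As $E_j=u^\ell$ in $B[u]$, the $u$-adic orders of $\xi_j$ and $\varphi(\xi_{j-1})$ differ by at most $H$. Taking minima gives $|pk-k|\le H$, so $|k|<\delta$ by \eqref{eq_hyp}. If the $\xi_j$ commute with $\Sigma$, then we see by using eigenbases that $k$ is one of the exponents in (K2), so $k=0$. For the last claim, take $\Xi_j=\{1\}$ and exchange the roles of the lattices.
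\end{proof}

\begin{lemma}\label{lem_universal}
The modules $M_j$ of the universal representation over $R$ contain free $R\pot{u}$-lattices $\fM_j$ that satisfy \textup{(K1)}, are stable under $\Sigma$, admit $G$-bases, and specialize to the Breuil--Kisin module at every point.
\end{lemma}

\begin{proof}
By \cite[Proposition 1.3, Corollary 1.5.1]{Kis08}, lattices of bounded height are parametrized by a projective $R$-scheme. The admissible ones form a closed subscheme. Its closed fiber is at most one reduced rational point by Lemma \ref{lem_order}, so it is a closed subscheme of $\Spec R$. It contains all points of $R$, so it is everything. We define $\fM_j$ as the limit of the resulting lattices over the Artinian quotients of $R$.

In a basis of $\fM_j$, the polar coefficients of $\bw_j$ vanish at all points, hence vanish. So $\bw_j$ is a section of $\GL_n/G$ over $R\pot{u}$. It lifts to $\GL_n$ by Lang's theorem and smoothness, which gives a $G$-basis.
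\end{proof}

We write $\bar M_j$ and $\bar\fM_j$ for the fibers over $\F$. Tameness of $\rhobar$ forces $\bar\fM$ to have the following shape.

\begin{lemma}\label{lem_shape}
There are homomorphisms $\theta_j\colon\Sigma\to G(O)$, elements $g_j\in G(O)$ and cocharacters $\nu_j$ of $G$ commuting with $\theta_j$, such that
\[
\psi_j(\zeta):=\theta_j(\zeta)\zeta^{\nu_j}=g_j\theta_{j-1}(\zeta)^pg_j^{-1},
\]
and there are $G$-bases of the $\bar\fM_j$ in which $\Sigma$ acts by $\theta_j$ and $\varphi$ has matrix $u^{\nu_j}g_j$.
\end{lemma}

\begin{proof}
Since $\rhobar$ is trivial on $\Gamma_L$, we have $\bar M_j=V_j\rpot{u}$ for $\Sigma$-stable $\F$-vector spaces $V_j$ with $\varphi(V_{j-1})=V_j$ and $\bw_j\in W(V_j)$. Choose $G$-bases of the $V_j$. Then $\Sigma$ acts by some $\chi_j\colon\Sigma\to G(\F)$, and $\varphi$ acts by some $g_j\in G(\F)$ with $\chi_j=g_j\chi_{j-1}^pg_j^{-1}$.

Lemma \ref{lem_order} with $\Xi_j=\End_\Sigma(V_j)$ shows that $\bar\fM_j$ is stable under this algebra. Hence $\bar\fM_j=u^{\beta_j}V_j\pot{u}$ for a central cocharacter $\beta_j$ of the centralizer $Z$ of $\chi_j$ in $\GL_n$. We claim that $\beta_j$ factors through $G$. As $\bw_j\in W(\bar\fM_j)$, the limit $\bw_0$ of $u^{-\beta_j}\bw$ at $u=0$ exists in the fixed locus $(\GL_n/G)^{\chi_j}$, and it is fixed by $\beta_j$. The $Z$-orbits in this fixed locus are open, because the surjection from $\mathfrak{gl}_n$ to a tangent space of $\GL_n/G$ remains surjective on $\Sigma$-invariants. So they are also closed, and $\bw$ is in the orbit of $\bw_0$. Since $\beta_j$ is central in $Z$, it fixes $\bw$, as claimed.

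The order of $\Sigma$ is prime to $p$, so we can lift the $\chi_j$ and then the $g_j$ to $O$, preserving the relations between them. The centralizer of $\chi_j$ in $G$ is smooth, so $\beta_j$ lifts to a cocharacter of it. The lift is still scalar on each eigenspace of $\chi_j$, and so is $g_j\beta_{j-1}g_j^{-1}$. Now multiply the basis of $V_j$ by $u^{\beta_j}$, and put $\theta_j(\zeta)=\chi_j(\zeta)\zeta^{\beta_j}$ and $\nu_j=p\,g_j\beta_{j-1}g_j^{-1}-\beta_j$.
\end{proof}

The weights of $\nu_j$ lie in $[a\ell,b\ell]$ by (K1), so Section \ref{sec_geometry} applies to $(\theta_j,\nu_j)$. We denote the resulting schemes by $Y_{P,j}$ and $Y_{0,j}$.

Lift the bases of Lemma \ref{lem_shape} to $G$-bases of the $\fM_j$. As the kernel of $G(R\pot{u})\to G(\F\pot{u})$ is pro-$p$, we can arrange that $\Sigma$ still acts by $\theta_j$. Let $G_j$ be the centralizer of $\theta_j$ in $G$, which is smooth. Let $R'$ be the completed local ring of $\prod_jG_{j,R}$ at the identity of the closed fiber, and $\fm$ its maximal ideal. It is a power series ring over $R$ in $\sum_j\dim\fg^{\theta_j}$ variables. Over $R'$, we multiply our bases by the universal element of $\prod_jG_j(R')$. Next we adjust them, as for the gauge bases of \cite[\S5]{LLHLM23}. The underlying contraction argument is that of \cite{PR09}.

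\begin{proposition}\label{prop_normal_form}
After changing the bases by $\theta_j$-invariant elements of $G(R'\pot{u})$ that are trivial modulo $u$ and modulo $\fm$, the Frobenius matrices take the form
\[
A_j=m_jX_jg_j.
\]
Here $m_j\in G_j(R')$, and $X_j\in G(R'[u,E_j^{-1}])$ satisfies \textup{(a)}, \textup{(b)} and \textup{(c)} of Definition \ref{defn_Y} for $P=E_j$. Modulo $\fm$, we have $m_j=1$ and $X_j=u^{\nu_j}$.
\end{proposition}

\begin{proof}
Let $B$ be an Artinian quotient of $R'$. Because $\fg\rpot{u}=u\fg\pot{u}\oplus\fg\oplus u^{-1}\fg[u^{-1}]$, there is a unique factorization into residually trivial elements
\[
A_jg_j^{-1}u^{-\nu_j}=k_jm_jn_j,
\]
where $k_j\in G(B\pot{u})$ is trivial at $0$, $m_j\in G(B)$, and $n_j\in G(B[u^{-1}])$ is trivial at $\infty$. The left side is $\theta_j$-invariant, hence so is each factor.

Suppose that all $k_j$ are trivial modulo $\fm^i$. Modulo $\fm^{i+1}$, write $k_j=1+\eta_j$, where $\eta_j\in u\fg\pot{u}\otimes\fm^i/\fm^{i+1}$ is $\theta_j$-invariant. Changing the bases by elements $1+\xi_j$ of the same kind multiplies $A_j$ on the left by $1-\xi_j+\Phi(\xi)_j$, where $\Phi(\xi)_j=\Ad(u^{\nu_j}g_j)\varphi(\xi_{j-1})$. A non-zero invariant family $\xi$ has $u$-adic order $k\ge\delta$, and then $\Phi(\xi)$ is invariant of order at least $pk-H>k$. So $1-\Phi$ is invertible, and we can make the $k_j$ trivial modulo $\fm^{i+1}$. In the limit, we get $k_j=1$ and set $X_j=n_ju^{\nu_j}$.

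By (K1), $E_j^{-a}X_j$ and $E_j^bX_j^{-1}$ are power series. Over each $B$, the elements $E_j^{\pm1}$ are Laurent polynomials of degree $\pm\ell$, so these two matrices are Laurent polynomials of degree at most $H$. Hence they are polynomials over $R'$. The other conditions can be checked over each $B$, where they hold by construction.
\end{proof}

Let $x_{j,k}\in\Mat(\fm)$ be the coordinates of $X_j$, as in \eqref{eq_coordinates}. We must now bound the number of further generators of $R'$. Restriction from $\Gamma_K$ to $\Gamma_{K_\infty}$ can have a kernel on tangent vectors, as described in \cite[\S5.4]{GLS15}, and we use (K4) to show that this kernel does not meet the tangent space of $R$.

\begin{proposition}\label{prop_generators}
Put $D'=\dim G+\sum_j\dim\fg^{\theta_j}$. There are $y_1,\dots,y_{D'}\in\fm$ which, together with the entries of the $x_{j,k}$, generate $R'$ topologically over $O$.
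\end{proposition}

\begin{proof}
For the first $\sum_j\dim\fg^{\theta_j}$ elements, take local coordinates of the $m_j\in G_j$. Let $T$ be the space of tangent vectors $\bt\colon R'/\varpi\to\F[\epsilon]$ that kill these and the $x_{j,k}$. We have to show that $\dim T\le\dim G$.

For $\bt\in T$, the Frobenius matrices are $u^{\nu_j}g_j$. So the bases define an isomorphism $M(\rhobar)\otimes\F[\epsilon]\to M(\rho_\bt)$ that respects $\varphi$, $\Sigma$ and $\bw$. It is induced by an element $1+\epsilon\xi_\bt\in G(\F[\epsilon])$ intertwining the two representations of $\Gamma_{K_\infty}$. The map $T\to\fg_\F$ given by $\bt\mapsto\xi_\bt$ is linear, being the logarithmic derivative of the matrix that expresses our bases in terms of the standard basis of the representation. We prove that it is injective.

Suppose that $\xi_\bt=0$. Then $\rho_\bt=(1+\epsilon c)\rhobar$ for a cocycle $c$ that vanishes on $\Gamma_{K_\infty}$, and the lattice at $\bt$ is $\bar\fM\otimes\F[\epsilon]$ with its constant bases. It suffices to show that $c$ vanishes on $\Gamma_L$. Indeed, then $c=0$, so $\bt$ is trivial on $R$, and reducing the bases modulo $u$ shows that $\bt$ is trivial on the remaining variables of $R'$.

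The restriction $c|_{\Gamma_L}$ is a homomorphism, and it cuts out a Kummer extension of exponent $p$ inside $L_\infty$. Write $L_i=L(\pi_L^{1/p^i})$. An element of $L^\times$ that is a $p$-th power in $L_i$ equals a power of the uniformizer $\pi_L^{1/p^{i-1}}$ times a $p$-th power in $L_{i-1}$. For $i\ge2$, its valuation shows that it is a $p$-th power in $L_{i-1}$. Thus $c|_{\Gamma_L}$ factors through $\Gal(L_1/L)$. Since $L_1=L(\pi^{1/p})$, the group $\Gamma_K$ acts on $\Gal(L_1/L)$ by the mod $p$ cyclotomic character, which is $\omega_N^{\ell/(p-1)}$ on inertia.

Let $\sigma\in\Gamma_L$ and view $\xi=c(\sigma)$ as an endomorphism of $M(\rhobar)$. It commutes with $\varphi$, and we have just seen that $u^{-\ell/(p-1)}\xi$ commutes with inertia. By Chevalley's lemma, $\bt$ factors through the image $R_1$ of $R'$ under a finite product of points. The representation $R_1^n$ is a lattice in a crystalline representation of $\Gamma_L$, and its Breuil--Kisin module is $\fM\otimes R_1$ by uniqueness. So (K4) holds over $R_1$, and therefore at $\bt$. Its residual part shows that $\sigma\bar\fM$ spans $A_{\mathrm{inf}}\otimes_{\fS}\bar\fM$, and its $\epsilon$-part then gives $\xi\bar\fM\subset J\otimes_{\fS}\bar\fM$. Modulo $p$, the ideal $J$ is generated by $u^{1+\ell/(p-1)}$. So $u^{-\ell/(p-1)}\xi$ maps $\bar\fM$ into $u\bar\fM$, hence into $u^\delta\bar\fM$ by (K2). The same is then true of $\xi$. The components of $\xi$ form finite sets $\Xi_j$ permuted by $\varphi$, so the first claim of Lemma \ref{lem_order} forces $\xi=0$.
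\end{proof}

\section{Approximation of monodromy}\label{sec_monodromy}

In this section, we show that $X_j$ satisfies condition (d) of Definition \ref{defn_Y} up to an error term. The error has to be small enough to survive a rescaling of $u$ by $\pi_L$. Iterating \eqref{eq_connection} gives a first bound, which we improve by using (K3) on a larger disc.

\begin{proposition}\label{prop_monodromy}
There are matrices $\Omega_j$ with entries in the ideal $\varpi(\pi_L,u)^{H-1}$ of $R'[u]$ such that $E_j(X_j'X_j^{-1}-X_j\Omega_jX_j^{-1})$ is polynomial.
\end{proposition}

\begin{proof}
Let $\val$ be the $\varpi$-adic order function on $R'[1/p]$, scaled so that $\val(\pi_L)=1$ and $\val(p)=\ell$. For a matrix $Z=\sum Z_ku^k$ of power series over $R'[1/p]$ and $r>0$, put $v_r(Z)=\inf_k(\val(Z_k)+kr)$. Then $v_r(Z\tilde Z)\ge v_r(Z)+v_r(\tilde Z)$ and $v_r(\varphi Z)=v_{pr}(Z)$. If $u^\delta$ divides $Z$, then
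\begin{equation}\label{eq_schwarz}
v_{r'}(Z)\ge v_r(Z)+(r'-r)\delta\qquad\text{for }r'\ge r.
\end{equation}

As $E_j$ is Eisenstein, we have $v_1(E_j^{-1})\ge-\ell$ and $v_r(E_j)=r\ell$ for $r\le1$. So the Euclidean division of $u^k$ by $E_j^i$ has a quotient with $v_r\ge r(k-i\ell)$ and a remainder with $v_r\ge rk$, for all $r\le1$. If $v_{1/p}(Z)>-\infty$, we may divide $Z$ term by term, and the sums converge for $v_1$. This gives the unique Weierstrass division $Z=E_j^iq+Z^\circ$ on the disc $|u|\le|\pi_L|$, with $\deg Z^\circ<i\ell$ and
\begin{equation}\label{eq_division}
v_{1/p}(q)\ge v_{1/p}(Z)-i\ell/p,\qquad v_1(Z^\circ)\ge v_1(Z).
\end{equation}

Define $\cN_j\in u\Mat(R'[1/p]\pot{u})$ by \eqref{eq_connection}. It is $\theta_j$-invariant by uniqueness, hence divisible by $u^\delta$. The matrices $A_j^+=E_j^{-a}A_j$ and $A_j^-=E_j^bA_j^{-1}$ are polynomial over $R'$, and so is $E_j^hA_j'A_j^{-1}$. Thus $uA_j'A_j^{-1}$ has $v_1\ge-H$, and it is divisible by $u^\delta$ by invariance. For $Z$ divisible by $u^\delta$, we get from \eqref{eq_schwarz} and \eqref{eq_hyp} that
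\[
v_1(pA_j\varphi(Z)A_j^{-1})\ge\ell-H+v_1(Z)+(p-1)\delta\ge v_1(Z).
\]
Iterating \eqref{eq_connection} therefore gives $v_1(\cN_j)\ge-H$.

Set $c=\ell+\min_jv_1(\cN_j)>-\infty$. We claim that $c>0$. Put $\eta_j=p\varphi(\cN_{j-1})$, so that $v_{1/p}(\eta_j)\ge c$ and
\begin{equation}\label{eq_cleared}
E_j^h\cN_j=-uE_j^hA_j'A_j^{-1}+A_j^+\eta_jA_j^-.
\end{equation}
Hence $v_{1/p}(E_j^h\cN_j)\ge\min(0,c)$. By (K3), the remainder of $E_j^h\cN_j$ upon division by $E_j^{h-1}$ vanishes at every point, so it is zero and the quotient is $E_j\cN_j$. Now \eqref{eq_division} and \eqref{eq_schwarz} yield
\[
\ell+v_1(\cN_j)\ge v_1(E_j\cN_j)\ge\min(0,c)+\frac{(p-1)\delta-(h-1)\ell}{p}.
\]
So $c>\min(0,c)$, which proves the claim. It follows that
\[
v_1(\eta_j)=\ell+v_p(\cN_{j-1})\ge c+(p-1)\delta>H.
\]

Write $\eta_j/u=E_j^hq_j+\Omega_j^\circ$ with $\deg\Omega_j^\circ<H$. Then $v_1(\Omega_j^\circ)>H-1$, so the coefficient of $u^k$ in $\Omega_j^\circ$ is divisible by $\varpi\pi_L^{H-1-k}$ in $\Mat(R')$. By \eqref{eq_cleared}, we have
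\[
E_j^h(A_j'A_j^{-1}-A_j\Omega_j^\circ A_j^{-1})=E_j^{h-1}\big(E_jA_j^+q_jA_j^--E_j\cN_j/u\big).
\]
The left side is a polynomial over $R'$, and the right side shows that its remainder upon division by $E_j^{h-1}$ is zero. We can thus take $\Omega_j=g_j\Omega_j^\circ g_j^{-1}$.
\end{proof}

\section{Proof of irreducibility}

We now put the pieces together. The first step is to record how the equations behave under rescaling.

\begin{lemma}\label{lem_rescale}
Let $B$ be an $O$-flat $R'$-algebra. Let $s\in B$ be a divisor of $\pi_L$ such that $x_{j,k}\in s^k\Mat(B)$ for all $j$ and $k$. Put
\[
P_j=s^{-\ell}E_j(su),\qquad \tilde X_j=X_j(su)s^{-\nu_j}.
\]
Then $P_j\in B[u^N]$, and $\tilde X_j$ lies in $G(B[u,P_j^{-1}])$, satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}, and has coordinates $s^{-k}x_{j,k}$. Moreover, $P_j(\tilde X_j'\tilde X_j^{-1}-\tilde X_j\tilde\Omega_j\tilde X_j^{-1})$ is polynomial for some $\tilde\Omega_j\in\varpi\Mat(B[u])$. In particular, $\tilde X_j$ defines an element of $Y_{P_j,j}(B/\varpi)$.
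\end{lemma}

\begin{proof}
The polynomial $P_j$ has coefficients in $B$ because $s^\ell$ divides $p$. Substituting $su$ in \eqref{eq_coordinates} gives the coordinates of $\tilde X_j$, and shows that $\tilde X_j\in\GL_n(B\rpot{u^{-1}})$. Put $\tilde\Omega_j=s\Ad(s^{\nu_j})\Omega_j(su)$. The matrix $\Omega_j(su)$ is divisible by $\varpi s^{H-1}$, and the weights of $\nu_j$ differ by at most $H$. So $\tilde\Omega_j\in\varpi\Mat(B[u])$. The remaining claims hold over $B[1/p]$ by Propositions \ref{prop_normal_form} and \ref{prop_monodromy}. They descend to $B$, since all the matrices involved have expansions in $\Mat(B\rpot{u^{-1}})$.
\end{proof}

Set $D=efd$. Since $\lambda$ is regular, $R$ is equidimensional of dimension $1+\dim G+D$ by \cite[Theorem 3.3.8]{Kis08} and \cite{Bal12}, see also \cite[Theorem A]{BG19}. Hence $R'$ is equidimensional of dimension $1+D'+D$.

\begin{proposition}\label{prop_small_points}
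Every irreducible component of $\Spec R'$ contains a point at which $y_1,\dots,y_{D'}$ vanish and $x_{j,k}$ is divisible by $\pi_L^k$ for all $j$ and $k$.
\end{proposition}

\begin{proof}
Recall that $\psi_j$ is conjugate to $\theta_{j-1}^p$. If $pk>0$ is an exponent of $\psi_j$, then $k$ is an exponent of $\theta_{j-1}$, so $pk\ge p\delta>H$. Thus Proposition \ref{prop_cone} applies to each $Y_{0,j}$. As $\dim\fg^{\psi_j}=\dim\fg^{\theta_{j-1}}$, the correction terms cancel in the sum over $j$, and the cone $Y=\prod_jY_{0,j}$ has dimension at most $D$. So we can choose polynomials $F_1,\dots,F_D$ over $O$ in the coordinates, homogeneous of positive weights, whose only common zero on $Y$ is the vertex. We view them as elements of $\fm$.

By Proposition \ref{prop_monodromy}, the $X_j$ define an element of $Y(R'/\varpi)$. By Proposition \ref{prop_generators}, the ring $R'/(\varpi,y)$ is then a quotient of the completed local ring of $Y$ at its vertex. Hence $R'/(\varpi,y,F)$ is Artinian. Let $\mathfrak q$ be a minimal prime of $R'$. The ring $R'/(\mathfrak q,y,F)$ is finite over $O$, and it has dimension at least $1$ by Krull's theorem. So it has a point $R'\to O'$.

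We claim that any such point has the required divisibility. If not, then after enlarging $O'$ we can find $s\in O'$ with
\[
0<\val(s)=\min_{j,k}\frac{\val(x_{j,k})}{k}<1.
\]
Apply Lemma \ref{lem_rescale} to this $s$. Each $P_j$ reduces to $u^\ell$ over the residue field of $O'$, so the $s^{-k}x_{j,k}$ reduce to an element of $Y$. It differs from the vertex by the choice of $s$. But the $F_i$ vanish on it by homogeneity, which is a contradiction.
\end{proof}

Proposition \ref{prop_generators} presents $R'/(y)$ as a quotient of the power series ring $O\pot{x}$ in the coordinates. Map $O\pot{x}$ to the ring of restricted power series $O\langle\tilde x\rangle$ by $x_{j,k}\mapsto\pi_L^k\tilde x_{j,k}$, and let $C$ be the maximal $O$-flat quotient of $O\langle\tilde x\rangle\otimes_{O\pot{x}}R'/(y)$. The points in Proposition \ref{prop_small_points} factor through $C$. In particular, $C\neq0$.

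\begin{proposition}\label{prop_affinoid}
The scheme $\Spec C$ is irreducible.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem_rescale} with $B=C$ and $s=\pi_L$. The polynomial $P_j$ splits over $O$, and it reduces to the sum of $u^\ell$ and a non-zero constant. As $p\nmid\ell$, its roots are distinct and non-zero modulo $\varpi$. We obtain a closed immersion
\[
\Spec C/\varpi\longrightarrow\prod_jY_{P_j,j}\otimes\F.
\]
Every closed point of the source lifts to a point of $C$, by flatness. At such a point, the generic types of $\tilde X_j$ at the roots of $P_j$ are those of $A_j$ at the roots of $E_j$, which are prescribed by (K2). By Lemma \ref{lem_type}, the special types are the same. So Proposition \ref{prop_flags} gives a monomorphism from $\Spec C/\varpi$ to a product $V$ of $ef$ flag varieties. Note that $V$ is integral of dimension at most $D$.

The completed local rings of $C[1/p]$ at maximal ideals are completed local rings of $(R'/(y))[1/p]$. They have dimension at least $D$, because every maximal ideal of $R'[1/p]$ has height $D'+D$. For a minimal prime $\mathfrak q$ of $C$, the ring $C/\mathfrak q$ is flat and topologically of finite type over $O$, so $C/(\mathfrak q,\varpi)$ also has dimension at least $D$. Its spectrum therefore dominates $V$.

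The fiber of our monomorphism over the generic point of $V$ is a single reduced point $\mathfrak p$. We have just seen that $\mathfrak p$ contains every minimal prime of $C$. The maximal ideal of $C_{\mathfrak p}$ is generated by the non-zero divisor $\varpi$, so $C_{\mathfrak p}$ is a discrete valuation ring. Hence $C$ has only one minimal prime.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The image of $\Spec C[1/p]$ in $\Spec R'[1/p]$ is connected by Proposition \ref{prop_affinoid}, and it meets every irreducible component by Proposition \ref{prop_small_points}. So $\Spec R'[1/p]$ is connected. It surjects onto $\Spec R[1/p]$, and Lemma \ref{lem_connected} shows that $R$ is a domain.
\end{proof}

\begin{thebibliography}{LLHLM23}

\bibitem[Alp14]{Alp14} J. Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014), 489--531.

\bibitem[Bal12]{Bal12} S. Balaji, \emph{$G$-valued potentially semistable deformation rings}, Ph.D. thesis, University of Chicago, 2012.

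\bibitem[Bar20]{Bar20} R. Bartlett, \emph{On the irreducible components of some crystalline deformation rings}, Forum Math. Sigma 8 (2020), arXiv:1904.12548.

\bibitem[Bar21]{Bar21} R. Bartlett, \emph{Degenerating products of flag varieties and applications to the Breuil--M\'ezard conjecture}, arXiv:2108.04094.

\bibitem[Bar23]{Bar23} R. Bartlett, \emph{Cycles relations in the affine grassmannian and applications to Breuil--M\'ezard for $G$-crystalline representations}, arXiv:2305.06455.

\bibitem[BLHL26]{BLHL26} R. Bartlett, B. V. Le Hung, B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A. Dotto, arXiv:2604.17466.

\bibitem[BG19]{BG19} R. Bellovin, T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019), 333--378.

\bibitem[BL20]{BL20} J. Booher, B. Levin, \emph{$G$-valued crystalline deformation rings in the Fontaine--Laffaille range}, arXiv:2010.02328.

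\bibitem[CHT08]{CHT08} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008), 1--181.

\bibitem[dJ95]{dJ95} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995), 5--96.

\bibitem[GLS14]{GLS14} T. Gee, T. Liu, D. Savitt, \emph{The Buzzard--Diamond--Jarvis conjecture for unitary groups}, J. Amer. Math. Soc. 27 (2014), 389--435.

\bibitem[GLS15]{GLS15} T. Gee, T. Liu, D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015), e2.

\bibitem[GL24]{GL24} I. Gleason, J. Louren\c{c}o, \emph{Tubular neighborhoods of local models}, Duke Math. J. 173 (2024).

\bibitem[Kis06]{Kis06} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in: Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006, 459--496.

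\bibitem[Kis08]{Kis08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008), 513--546.

\bibitem[Kis09]{Kis09} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009), 1085--1180.

\bibitem[Kis10]{Kis10} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010), 967--1012.

\bibitem[LLHLM18]{LLHLM18} D. Le, B. V. Le Hung, B. Levin, S. Morra, \emph{Potentially crystalline deformation rings and Serre weight conjectures: shapes and shadows}, Invent. Math. 212 (2018), 1--107.

\bibitem[LLHLM22]{LLHLM22} D. Le, B. V. Le Hung, B. Levin, S. Morra, \emph{Extremal weights and a tameness criterion for mod $p$ Galois representations}, arXiv:2206.06442.

\bibitem[LLHLM23]{LLHLM23} D. Le, B. V. Le Hung, B. Levin, S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023), 1277--1488, arXiv:2007.05398.

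\bibitem[Lee23]{Lee23} H. Lee, \emph{Emerton--Gee stacks, Serre weights, and Breuil--M\'ezard conjectures for $\GSp_4$}, arXiv:2304.13879.

\bibitem[PR09]{PR09} G. Pappas, M. Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009), 625--663.

\bibitem[TW95]{TW95} R. Taylor, A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995), 553--572.

\bibitem[Wil95]{Wil95} A. Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995), 443--551.

\end{thebibliography}

\end{document}
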